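# Area-Preserving Anisotropic Curvature Flow of Planar Clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar clusters whose chambers have fixed areas and whose interfaces move by anisotropic curvature. We prove that every flat flow converges, at a polynomial rate, to a cluster bounded by a stationary network of Wulff arcs. The number of chambers, the initial topology and the mobilities are arbitrary. The surface tensions need only satisfy the strict triangle inequality, and the anisotropy is analytic and elliptic. This extends the one-chamber convergence theorems of [JMPS, KK] to flows with junctions. The main step is a quantitative Alexandrov theorem for clusters that holds across changes of topology. We also bound the total displacement of the flow without any symmetry assumption.

## 1. Introduction

This paper concerns the large-time limit of area-preserving anisotropic curvature flow in the plane with any number of phases. A *cluster* is a partition $\mathcal E=(E_0,\dots,E_N)$ of $\mathbb R^2$ whose *chambers* $E_1,\dots,E_N$ are bounded sets of finite perimeter. Its energy is
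$$P(\mathcal E)=\sum_{0\le i<j\le N}\sigma_{ij}\int_{\partial^*E_i\cap\partial^*E_j}\phi(\nu)\,d\mathcal H^1 .$$
Fix areas $|E_i|=m_i>0$ for $i\geq1$. The formal $L^2$-gradient flow of $P$ moves the interface between $E_i$ and $E_j$ with velocity
$$V=\psi_{ij}^\circ(\nu)\,\big(-\sigma_{ij}\kappa^\phi+\lambda_i-\lambda_j\big)\tag{1.1}$$
along the normal $\nu$ pointing from $E_i$ to $E_j$, while the tensions balance at junctions. Here $\kappa^\phi$ is the anisotropic curvature and $\psi_{ij}^\circ$ is the dual norm of $\psi_{ij}$. The pressures $\lambda_i(t)$, with $\lambda_0=0$, enforce the constraints. This is a basic model for the relaxation of a dry foam or of a mixture of immiscible phases.

We assume the following throughout.

- The tensions satisfy $\sigma_{ii}=0$, $\sigma_{ij}=\sigma_{ji}>0$ for $i\ne j$, and $\sigma_{ik}<\sigma_{ij}+\sigma_{jk}$ for distinct $i,j,k$.
- The anisotropy $\phi$ is a norm, and $\gamma(\theta):=\phi(\cos\theta,\sin\theta)$ is real analytic with $\gamma+\gamma''>0$.
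- The mobilities $\psi_{ij}=\psi_{ji}$ are arbitrary norms.

Ordinary soap bubbles correspond to the Euclidean norm and equal tensions.

### 1.1. Long-time behavior of the evolution

For one chamber the picture is well understood. Julin, Morini, Ponsiglione and Spadaro [JMPS] proved that isotropic flat flows converge exponentially to unions of equal disks. Kim and Kwon [KK] proved the corresponding result for smooth anisotropies. See [Kim] for crystalline anisotropies, [JMOS] for three dimensions, and [AJJ] for eventual regularity. These works start from an explicit list of the critical points.

For $N\ge2$ there is no such list, and edges and cells can collapse. The Łojasiewicz–Simon inequalities available for networks [PP, GNP] are local: they hold near a given regular network, within its topological type. The stability theorems for double bubbles under surface diffusion [AAG, GG] are local in the same sense. Yet [PP] shows, for the unconstrained flow, that a network can degenerate in infinite time. We know of no earlier convergence theorem for (1.1) from general initial data, even for two isotropic chambers.

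We first describe the possible limits. For an oriented curve, let $\nu$ be the unit normal pointing to its right, and let $\xi=\nabla\phi(\nu)$ be the Cahn–Hoffman vector. A *stationary network* $\Gamma$ consists of pressures $\lambda_i$ and finitely many oriented $C^2$ arcs. Each arc $e$ carries a left phase $i_e$, a right phase $j_e\neq i_e$ and the tension $\sigma_e=\sigma_{i_ej_e}$. We require two conditions.

1. On $e$ we have $\sigma_e\kappa^\phi=\lambda_{i_e}-\lambda_{j_e}$. Thus $e$ is a segment or runs along a translated and dilated Wulff shape.
2. At every point, the *forces* $\sigma_e\xi$ of the arc ends located there, each oriented away from the point, add up to zero.

The network *bounds* $\mathcal E$ if, for all smooth $X$ and all $i\ge1$,
$$\int_{E_i}\operatorname{div}X=\sum_{i_e=i}\int_eX\cdot\nu\,ds-\sum_{j_e=i}\int_eX\cdot\nu\,ds .$$
Its energy is $P(\Gamma)=\sum_e\sigma_e\int_e\phi(\nu)\,ds$. Arcs may overlap, which records a cell that has collapsed onto a curve. If there is no overlap of positive length, then $P(\Gamma)=P(\mathcal E)$ and $\mathcal E$ is a stationary cluster in the usual sense.

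We write $K(\mathcal E)$ for the closed interface of $\mathcal E$, and $\mathcal E\Delta\mathcal F$ for the set where two clusters have different phases. An *initial cluster* is a cluster $\mathcal E_0$ with areas $m_i$, with $P(\mathcal E_0)\le M$, and with $|K(\mathcal E_0)|=0$. By the *data* we mean $N,\sigma,\phi,\psi,m,M$.

**Theorem 1.1.** *Let $\mathcal E(t)$ be any area-preserving flat flow (Section 4) starting from an initial cluster $\mathcal E_0$. There are a cluster $\mathcal E_\infty$ with areas $m_i$ and a stationary network $\Gamma_\infty$ bounding it, with $P(\mathcal E_\infty)\le P(\Gamma_\infty)\le P(\mathcal E_0)$, such that*
$$|\mathcal E(t)\Delta\mathcal E_\infty|+\operatorname*{ess\,sup}_{\mathcal E(t)\Delta\mathcal E_\infty}\operatorname{dist}(\cdot,\Gamma_\infty)\le C\,t^{-\beta}\qquad\text{for all }t\ge1 .\tag{1.2}$$
*The exponent $\beta>0$ depends only on the data, while $C$ may depend on the flow. If the arcs of $\Gamma_\infty$ do not overlap, then $P(\mathcal E(t))\to P(\mathcal E_\infty)$.*

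No rigid motions and no subsequences of times appear in (1.2). We do not exclude overlaps in the limit, and we do not determine the optimal rate. For $N=1$, the exponential rate of [KK] is stronger than (1.2).

The theorem rests on a geometric inequality for *regular clusters*. These are clusters whose interface is a finite network of $C^2$ edges with balanced junctions (Definition 2.1). Given $\lambda\in\mathbb R^N$, set
$$\varepsilon(\mathcal E,\lambda):=\sum_e\int_e\big|\sigma_e\kappa^\phi-\lambda_{i_e}+\lambda_{j_e}\big|\,ds .$$

**Theorem 1.2 (Quantitative Alexandrov theorem for clusters).** *There are a finite set $\mathcal V\subset\mathbb R$ and constants $\alpha\in(\frac12,1)$, $\varepsilon_0\in(0,1)$ and $C$, depending only on the data, with the following properties. Let $\mathcal E$ be a regular cluster with areas $m_i$ and $P(\mathcal E)\le M$. Let $\lambda\in\mathbb R^N$ and $\varepsilon=\varepsilon(\mathcal E,\lambda)$.*

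1. *If $\varepsilon\le\varepsilon_0$, then $|\lambda|\le C$, and $\mathcal E$ has at most $C$ edges and junctions.*
2. *In all cases,*
$$\operatorname{dist}\big(P(\mathcal E),\mathcal V\big)^\alpha\le C\varepsilon .\tag{1.3}$$

In particular, stationary regular clusters with given areas have only finitely many energies below any bound. The theorem assumes no bound on the number of cells and no lower bound on the lengths of edges.

In [JMPS, KK] the topology is controlled by applying the Gauss–Bonnet theorem to each boundary curve. For clusters this gives no information on small hexagonal cells. We use instead the force diagram of the network, in which every junction occupies a definite area, and we compute the total area of the diagram. The diagram is Maxwell's reciprocal figure, applied to foams by Moukarzel [Mou]. Counting vertices by the areas of their force polygons is in the spirit of Serre's determinantal masses [Ser].

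For (1.3) we treat the edge lengths as free real variables and impose the incidence relations by multipliers. The resulting function is analytic even where lengths vanish. The classical Łojasiewicz inequality therefore covers all degenerations at once.

### 1.2. Uniform bounds

Kim and Kwon also asked how far the limit can lie from the initial set. They obtained a bound when $\phi$ and $\psi$ have enough reflection symmetries. The next result needs no symmetry, although, unlike theirs, the bound depends on the initial energy.

**Theorem 1.3.** *There is $R$, depending only on the data, such that every flat flow from an initial cluster satisfies*
$$\mathcal E(t)\Delta\mathcal E_0\subset\{\operatorname{dist}(\cdot,K(\mathcal E_0))\le R\}\qquad\text{and}\qquad\sum_n|\mathcal E(t_{n+1})\Delta\mathcal E(t_n)|\le R$$
*for all $t\geq0$ and all increasing sequences $t_n\ge0$.*

The limit can be identified at low energy. Let $P_{\min}$ be the infimum of $P$ over clusters with areas $m_i$.

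**Corollary 1.4.** *There is $\delta_0>0$ such that, if $P(\mathcal E_0)\le P_{\min}+\delta_0$, then $\mathcal E_\infty$ is a minimizing cluster and $P(\mathcal E(t))\to P_{\min}$.*

For ordinary soap bubbles, the limit is then the standard double bubble if $N=2$ [FABHZ] and the standard triple bubble if $N=3$ [Wic].

### 1.3. The flat flow

We use the minimizing movements of [ATW, LS], with the area penalization of [MSS]. For partitions such schemes go back to Caraballo [Car]. In [BCK] the dissipation measures the distance to each chamber separately. We measure the distance to the whole interface, which accommodates unequal tensions and pair-dependent mobilities. For $N=1$ our scheme is that of [KK]. As there, we do not address whether flat flows solve (1.1) in the sense of distributions.

### 1.4. Outline of the paper

Section 2 collects notation and properties of junctions. Section 3 proves Theorem 1.2. Section 4 introduces the scheme and shows that its steps are regular clusters. Section 5 proves Theorems 1.1 and 1.3. The standard estimates for the scheme are proved in Appendix A.

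## 2. Preliminaries

### 2.1. Notations

Positive constants $c,C$ depend only on the data unless stated otherwise. Inclusions between measurable sets are understood up to null sets.

The interface $K(\mathcal E)$ is the union of the supports of the measures $D1_{E_i}$. Each component of its complement lies in one phase. We write $\mu_{\mathcal E}$ for the energy measure, whose total mass is $P(\mathcal E)$, and $\operatorname{Per}$ for the Euclidean perimeter. The closed $r$-neighborhood of a set $K$ is $\mathcal N_r(K)$. By the triangle inequality for $\sigma$, the energy is lower semicontinuous under $L^1_{\rm loc}$ convergence [AB].

### 2.2. Anisotropic curvature and regular clusters

Set $a^\perp=(a_2,-a_1)$ and $a\times b=a\cdot b^\perp$. Along an oriented curve with arclength $s$, write $\tau=(-\sin\theta,\cos\theta)$ for the tangent, so that $\nu=\tau^\perp=(\cos\theta,\sin\theta)$. Then
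$$\xi=\gamma\nu+\gamma'\tau,\qquad\xi\times\tau=\phi(\nu),\qquad\partial_s\xi=\kappa^\phi\tau,\qquad\kappa^\phi=(\gamma+\gamma'')\,\partial_s\theta.\tag{2.1}$$
Reversing the orientation changes the signs of $\xi$ and $\kappa^\phi$.

Fix $\vartheta_0>0$. Any value is allowed in Theorem 1.2, with constants depending on it. We use the value given by Proposition 4.3.

**Definition 2.1.** A cluster is *regular* if its interface is a finite union of embedded curves, called *edges*, with the following properties.

- Each edge is $C^2$ up to its ends and separates two different phases.
- Edges are closed loops or end at *junctions*, and they meet only at junctions.
- At each junction at least three ends meet, consecutive ends make angles at least $\vartheta_0$, and the forces add up to zero.

We orient all edges and mark one point on each loop. The junctions and the marked points are the *vertices*. Given $\lambda$, put
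$$p=\sum_i\lambda_i1_{E_i},\qquad p_e=\lambda_{i_e}-\lambda_{j_e},\qquad w=\sigma_e\kappa^\phi-p_e\ \text{ on }e .$$
Thus $\varepsilon=\int_K|w|\,ds$. By the balance of forces, the first variation of $P$ along a smooth field $X$ is
$$\delta P(X)=\sum_e\sigma_e\int_e\xi\times\partial_sX\,ds=\sum_e\sigma_e\int_e\kappa^\phi X\cdot\nu\,ds=\int p\operatorname{div}X+\int_KwX\cdot\nu\,ds.\tag{2.2}$$

**Lemma 2.2.** *At a junction of a regular cluster at most $C$ ends meet, and their outgoing tangents do not lie in a closed half-plane. Their forces, in counterclockwise order, are the sides of a positively oriented convex polygon of area at least $c$.*

*Proof.* There are at most $2\pi/\vartheta_0$ ends. Since $\xi\times\partial_\theta\xi=\gamma(\gamma+\gamma'')>0$, the map $\tau\mapsto\xi/|\xi|$ is an odd, orientation-preserving homeomorphism of the circle. The forces therefore have at least three distinct directions, in counterclockwise order, and they add up to zero. Hence they form a positively oriented convex polygon and do not lie in a closed half-plane. By oddness, neither do the tangents.

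Some two consecutive tangents make an angle in $[\vartheta_0,2\pi/3]$. The corresponding sides span a triangle of area at least $c$ inside the polygon. ∎

## 3. Quantitative Alexandrov Theorem

We begin with the pressures.

**Lemma 3.1.** *Let $\mathcal E$ be a cluster with $P(\mathcal E)\le M$ and $m_i/2\le|E_i|\le2m_i$. There are smooth fields $X_1,\dots,X_N$ with $\|X_i\|_{C^1}\le C$ such that the matrix $Q_{ij}=\int_{E_j}\operatorname{div}X_i$ satisfies $\|Q^{-1}\|\le C$. If $\mathcal E$ is regular, then $|\lambda|\le C(1+\varepsilon(\mathcal E,\lambda))$ for every $\lambda$.*

*Proof.* Let $f_i$ be the mollification of $1_{E_i}$ at scale $\delta$, and let $X_i=\frac{x}{2\pi|x|^2}*f_i$, so that $\operatorname{div}X_i=f_i$. The kernel lies in $L^1+L^\infty$, while $f_i$ and $\nabla f_i$ are bounded in $L^1\cap L^\infty$. Hence $\|X_i\|_{C^1}\le C(\delta)$.

Since $\|f_i-1_{E_i}\|_{L^1}\le C\delta$, we have $Q=\operatorname{diag}(|E_i|)+O(\delta)$. Fix $\delta$ small. Finally, (2.2) with $X=X_i$ gives $|Q\lambda|\le C(M+\varepsilon)$. ∎

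Say that quantities $y_e$ attached to the edges satisfy *Kirchhoff's law* if, at each vertex, their sum over outgoing edges equals their sum over incoming edges. For each phase $i$, the numbers $1_{\{i_e=i\}}-1_{\{j_e=i\}}$ satisfy this law, as one sees by going once around the vertex. So do the $p_e$.

**Lemma 3.2.** *For a regular cluster, there are vectors $y_e\in\mathbb R^2$ satisfying Kirchhoff's law such that*
$$|\sigma_e\xi(x)-p_ex-y_e|\le2\varepsilon\qquad\text{for all }x\in e.\tag{3.1}$$

*Proof.* By (2.1), the function $Y_e=\sigma_e\xi-p_ex$ has derivative $w\tau$ along $e$. At each vertex, the values there of the outgoing $Y_e$ and of the incoming $Y_e$ have the same sum. This follows from the balance of forces and Kirchhoff's law for $p_e$.

Let $y_e^0$ be the value of $Y_e$ at the start of $e$. The errors in Kirchhoff's law for $y^0_e$ then have total size at most $\varepsilon$. They add up to zero on each connected component of the graph. Remove them by a flow on a spanning tree of each component. The correction on a tree edge is the sum of the errors on one side of it, so it has size at most $\varepsilon$. ∎

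By Kirchhoff's law, each component of the measure $\sum_ey_e\otimes\nu\,\mathcal H^1|_e$ is curl free. Hence there is a map $g_0$, constant on each component of $\mathbb R^2\setminus K$, whose left value minus its right value along $e$ is $y_e$. Define
$$g(x)=g_0(x)+p(x)\,x .$$
Its left and right traces satisfy
$$|g^L-g^R-\sigma_e\xi|\le2\varepsilon\qquad\text{on }e.\tag{3.2}$$
At a junction $z$, the limits of $g$ in the successive sectors, in counterclockwise order, are the vertices of a closed polygon. Let $A(z)$ be its signed area.

**Proposition 3.3 (Gauss–Bonnet formula for clusters).**
$$\sum_zA(z)+\sum_i\lambda_i^2|E_i|=\frac12\sum_e(\lambda_{i_e}+\lambda_{j_e})\int_e(g^L-g^R)\cdot\nu\,ds.\tag{3.3}$$

*Proof.* Let $b=\frac12\,g^R\times g^L$ along each edge. It changes sign when the edge is reversed. By the shoelace formula, $A(z)$ is the sum of the values of $b$ at $z$ over the ends there, oriented outward. The two ends of a loop cancel. Therefore
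$$\sum_zA(z)=-\sum_e\int_e\partial_sb\,ds.$$
Write $i=i_e$ and $j=j_e$. Since $\partial_sg^L=\lambda_i\tau$ and $\partial_sg^R=\lambda_j\tau$,
$$-2\,\partial_sb=\lambda_j\,g^L\cdot\nu-\lambda_i\,g^R\cdot\nu=(\lambda_i+\lambda_j)(g^L-g^R)\cdot\nu-(\lambda_ig^L-\lambda_jg^R)\cdot\nu .$$
In each cell of phase $i$ we have $\operatorname{div}g=2\lambda_i$, and $\lambda_0=0$. By the divergence theorem, the last bracket integrates over all edges to $2\sum_i\lambda_i^2|E_i|$. ∎

For a single Wulff shape, (3.3) reads $P=2\lambda|E|$. For a stationary soap bubble cluster with unit tensions and triple junctions, every $A(z)$ equals $\sqrt3/4$, so (3.3) counts the junctions exactly.

**Proof of Theorem 1.2(1).** Lemma 3.1 gives $|\lambda|\le C$. By (3.2), the sides of the polygon at $z$ differ from the forces by at most $2\varepsilon$. Lemma 2.2 then gives $A(z)\ge c-C\varepsilon\ge c/2$ if $\varepsilon_0$ is small.

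The right side of (3.3) is at most $C$. This bounds the number of junctions, and hence the number of edges ending at junctions. Finally, each loop has $\int|\kappa^\phi|\,ds\ge c$, while $\int_K|\kappa^\phi|\,ds\le C$. ∎

**Proof of Theorem 1.2(2).** We will include $0$ in $\mathcal V$, so we may assume $\varepsilon\le\varepsilon_0$. By part (1), the oriented graph of $\mathcal E$ with its labels $i_e,j_e$ belongs to a finite list. It suffices to treat one such graph. Let $e^-$ and $e^+$ be the initial and final vertices of $e$.

*Step 1: a Lagrangian.* Consider the Banach space of tuples $U=(x_z,L_e,q_e,\lambda,\theta_e)$, where
$$x_z,\,q_e\in\mathbb R^2,\qquad L_e\in\mathbb R,\qquad\lambda\in\mathbb R^N,\qquad\theta_e\in C([0,1]).$$
No sign is imposed on $L_e$. Set $\zeta_e(t)=x_{e^-}+L_e\int_0^t\tau(\theta_e)$ and
$$\mathcal L(U)=\sum_i\lambda_im_i+\sum_e\Big\{\sigma_eL_e\int_0^1\gamma(\theta_e)\,dt-\frac{p_e}2\int_0^1\zeta_e\times\zeta_e'\,dt+q_e\times\big(x_{e^+}-\zeta_e(1)\big)\Big\}.$$
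This function is smooth, and its second derivative is bounded on bounded sets.

*Step 2: the cluster is almost critical.* The edges of one component of $K$, weighted by $1_{\{i_e=i\}}-1_{\{j_e=i\}}$, form a cycle. We may therefore translate the components separately without changing the areas given by Green's formula. Lemma 3.2 remains valid if we subtract from $y_e$ the translation vector times $p_e$. Each component has diameter at most $C$, so we may assume that all of them lie in $B_C(0)$. It does not matter that they may now intersect.

Let $U$ consist of the vertices, the lengths, the given pressures, the angle functions of the constant speed parametrizations with $\theta_e(0)\in[0,2\pi)$, and
$$q_e=y_e+\tfrac12p_ex_{e^+}.$$
Then $\|U\|\le C$. Green's formula and $|E_i|=m_i$ give
$$\mathcal L(U)=P(\mathcal E),\qquad\partial_\lambda\mathcal L(U)=0,\qquad\partial_q\mathcal L(U)=0 .$$
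For variations of $x,L,\theta$, we have
$$\delta\Big(L\int_0^1\gamma(\theta)\Big)=\int_0^1\xi\times\delta\zeta',\qquad\delta\Big(\frac12\int_0^1\zeta\times\zeta'\Big)=\int_0^1\zeta\times\delta\zeta'-\frac12\big[\zeta\times\delta\zeta\big]_0^1 .$$
With our choice of $q_e$, the term of $\mathcal L$ belonging to $e$ therefore varies by
$$\int_0^1(\sigma_e\xi-p_e\zeta_e-y_e)\times\delta\zeta_e'\,dt+\Big[\big(y_e+\tfrac12p_ex_z\big)\times\delta x_z\Big]_{z=e^-}^{z=e^+}.$$
The brackets cancel in the sum over $e$, by Kirchhoff's law for $y_e$ and $p_e$. Thus (3.1) gives
$$\|D\mathcal L(U)\|\le C\varepsilon.\tag{3.4}$$

*Step 3: reduction to finite dimensions.* The function $\Phi(\theta)=\int_0^\theta(\gamma+\gamma'')$ is an analytic diffeomorphism of $\mathbb R$. Define $G(x,L,q,\lambda,a,b)$ by inserting $\theta_e(t)=\Phi^{-1}(a_e+b_et)$ into $\mathcal L$. Then $G$ is real analytic on a Euclidean space, and it depends only on the graph and the data.

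For our cluster, take $a_e=\Phi(\theta_e(0))$ and $b_e=L_ep_e/\sigma_e$. Since $\frac d{dt}\Phi(\theta_e)=L_e(p_e+w)/\sigma_e$,
$$\sup_t\big|\theta_e(t)-\Phi^{-1}(a_e+b_et)\big|\le C\varepsilon.\tag{3.5}$$
The point $Y=(x,L,q,\lambda,a,b)$ lies in a fixed closed ball $\mathcal B$. By (3.4), (3.5) and Taylor's formula,
$$|G(Y)-P(\mathcal E)|\le C\varepsilon^2,\qquad|\nabla G(Y)|\le C\varepsilon.\tag{3.6}$$

*Step 4: conclusion.* The Łojasiewicz inequality [Ło] says that near each critical point $Y_0$ of a real analytic function $G$,
$$|G-G(Y_0)|^\alpha\le C|\nabla G|$$
for some $C$ and some $\alpha\in(\frac12,1)$. Cover the critical points in $\mathcal B$ by finitely many such neighborhoods, and take the largest of the exponents. On the rest of $\mathcal B$, the gradient is bounded away from zero.

Let $\mathcal V$ consist of $0$ and the finitely many values $G(Y_0)$ used. Then $\operatorname{dist}(G,\mathcal V)^\alpha\le C|\nabla G|$ on $\mathcal B$. Together with (3.6) and $1/\alpha<2$, this gives (1.3). ∎

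**Corollary 3.4.** *Consider regular clusters as in Theorem 1.2, and decrease $\varepsilon_0$ if necessary.*

1. *There is $r_0\in(0,1]$, depending only on the data, such that if $\varepsilon\le\varepsilon_0$, then $\mu_{\mathcal E}(B_r(x))\ge cr$ for all $x\in K(\mathcal E)$ and $r\le r_0$.*
2. *Suppose that $\varepsilon(\mathcal E^n,\lambda^n)\to0$, that the chambers are uniformly bounded, and that $\mathcal E^n\to\mathcal E$ in $L^1$. Then there is a stationary network $\Gamma$ bounding $\mathcal E$ such that, along a subsequence, $P(\mathcal E^n)\to P(\Gamma)$ and $K(\mathcal E^n)\to\Gamma$ in Hausdorff distance.*

*Proof.* (1) Let $K'$ be the component of $K$ containing $x$, and let $\delta$ be its diameter. Apply (2.2) to a field equal to $y\mapsto y-x$ near $K'$ and to zero near the other components. We get
$$\mu_{\mathcal E}(K')\le\delta\,\big(C\mu_{\mathcal E}(K')+\varepsilon\big).$$
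Also $\mu_{\mathcal E}(K')\ge c\delta$. For small $\varepsilon_0$, the last term is absorbed and $\delta\ge c$. The claim follows because $K'$ is connected.

(2) Pass to a subsequence along which the graph is fixed and the vertices, lengths, pressures and initial angles converge. By (3.5), the parametrized edges converge in $C^1([0,1])$ to points or to arcs with $\sigma_e\kappa^\phi=p_e$. Let $\Gamma$ consist of the arcs.

On an edge that shrinks to a point, the oscillation of $\xi$ tends to zero, so the forces at its two ends cancel in the limit. Summing the balance of forces over all vertices with a common limit shows that $\Gamma$ is stationary. The energies and the divergence theorem pass to the limit. Since components have diameter at least $c$, the collapsed edges lie on $\Gamma$. ∎

## 4. The Flat Flow

Given a cluster $\mathcal F$, let $d=\operatorname{dist}(\cdot,K(\mathcal F))$. Define $c_i=0$ on $F_i\cup K(\mathcal F)$, and
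$$c_i(x)=\min_{y\in K(\mathcal F)}\psi_{ij}(x-y)\qquad\text{for }x\in F_j\setminus K(\mathcal F),\quad j\ne i .$$
These functions are $C$-Lipschitz, and $cd\le c_i\le Cd$ outside $F_i$. For a time step $h>0$, set
$$\mathcal D(\mathcal E,\mathcal F)=\sum_{i=0}^N\int_{E_i}c_i\,dx,\qquad J_h(\mathcal E)=P(\mathcal E)+\frac1{\sqrt h}\sum_{i=1}^N\big||E_i|-m_i\big| .$$
Starting from $\mathcal E_0$, let $\mathcal E_k$ be any minimizer of
$$J_h(\cdot)+\tfrac1h\,\mathcal D(\cdot,\mathcal E_{k-1}).$$
Since $c_i\to\infty$ at infinity for $i\ge1$, the direct method gives a minimizer among partitions whose chambers have finite area. Its chambers are bounded by Lemma 4.2(i) below.

Put $\mathcal E^h(t)=\mathcal E_{\lfloor t/h\rfloor}$. An *area-preserving flat flow* is a family $\mathcal E(t)$ such that, for some sequence $h_n\to0$, we have $|\mathcal E^{h_n}(t)\Delta\mathcal E(t)|\to0$ for all $t\ge0$.

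**Theorem 4.1.** *Every initial cluster admits a flat flow. Every flat flow satisfies $|E_i(t)|=m_i$, $P(\mathcal E(t))\le P(\mathcal E_0)$ and $|\mathcal E(s)\Delta\mathcal E(t)|\le C|t-s|^{1/2}$.*

The proof is given in Section 5.1, once the discrete flows are known to be uniformly bounded. We abbreviate
$$K_k=K(\mathcal E_k),\qquad\mu_k=\mu_{\mathcal E_k},\qquad J_k=J_h(\mathcal E_k),\qquad v_k=h^{-1}\mathcal D(\mathcal E_k,\mathcal E_{k-1})^{1/2}.$$
Comparison with $\mathcal E_{k-1}$ gives
$$J_k+hv_k^2\le J_{k-1}\le M.\tag{4.1}$$
In particular, the areas differ from $m_i$ by at most $M\sqrt h$. From now on $h\le h_0$, where $h_0\le1$ is small and depends only on the data. Lemma 3.1 then applies to every $\mathcal E_k$.

### 4.1. Standard estimates

The following are multiphase versions of estimates in [LS, MSS]. They are proved in Appendix A.

**Lemma 4.2.** *Let $k\ge1$ and $d=\operatorname{dist}(\cdot,K_{k-1})$.*

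(i) *We have $d\le C\sqrt h$ on $\mathcal E_k\Delta\mathcal E_{k-1}$, and hence on $K_k$.*

(ii) *If $\mathcal E_k\Delta\mathcal E'$ lies in a disk of radius $\sqrt h$, then $P(\mathcal E_k)\le P(\mathcal E')+Ch^{-1/2}|\mathcal E_k\Delta\mathcal E'|$.*

(iii) *Let $Z$ be the complement of the union of one or two phases of $\mathcal E_k$. If $|Z\cap B_r(x)|>0$ for all $r>0$, then $|Z\cap B_r(x)|\ge cr^2$ for $r\le c\sqrt h$. Moreover, $cr\le\mu_k(B_r(x))\le Cr$ for $x\in K_k$ and $r\le c\sqrt h$.*

(iv) *We have $\int d^2\,d\mu_k\le Ch^2v_k^2$.*

(v) *Let $k\ge2$. Then $|\mathcal E_k\Delta\mathcal E_{k-1}|\le Chv_k$. Also $|\{d\le\ell\}|\le C\ell$ for $\ell$ up to any fixed multiple of $\sqrt h$.*

### 4.2. Elliptic regularity

For isotropic energies, finiteness results of the following kind are in [Mor, CLM]. We include a proof that covers our setting.

**Proposition 4.3.** *There is $\vartheta_0=\vartheta_0(\sigma,\phi)>0$ such that every $\mathcal E_k$ with $k\ge1$ is a regular cluster. There is $\lambda^k\in\mathbb R^N$ such that, on each edge,*
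$$\sigma_e\kappa^\phi+\frac{c_{i_e}-c_{j_e}}h=\lambda^k_{i_e}-\lambda^k_{j_e}.\tag{4.2}$$
*If $|\lambda^k|<h^{-1/2}$, then the chambers of $\mathcal E_k$ have areas exactly $m_i$.*

*Proof.* Write $\mathcal E=\mathcal E_k$ and $\mu=\mu_k$.

*Step 1: the Euler–Lagrange equation.* For $X\in C_c^\infty(\mathbb R^2;\mathbb R^2)$, let $\ell(X)$ be the first variation of $P+\mathcal D/h$, and let $V_i(X)=\int_{E_i}\operatorname{div}X$. Let $\Lambda$ be the set of $\lambda\in[-h^{-1/2},h^{-1/2}]^N$ such that $\lambda_i=h^{-1/2}\operatorname{sgn}(m_i-|E_i|)$ whenever $|E_i|\ne m_i$. Minimality gives
$$\ell(X)\ge\min_{\lambda\in\Lambda}\sum_i\lambda_iV_i(X)\qquad\text{for all }X.$$
Separate $\ell$ from the compact convex set $\{\sum_i\lambda_iV_i:\lambda\in\Lambda\}$ in the finite-dimensional span of $\ell,V_1,\dots,V_N$. This shows that
$$\ell=\sum_i\lambda_i^kV_i\qquad\text{for some }\lambda^k\in\Lambda.\tag{4.3}$$
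The last assertion of the proposition follows.

*Step 2: blow-ups are cones.* Fix $x\in K_k$. Let $\|y\|=\phi(y^\perp)$ and $D_r=\{y:\|y-x\|<r\}$. For almost every $r$, the trace of $\mathcal E$ on $\partial D_r$ has finitely many jumps. Let $n(r)$ be the sum of their tensions. The cone over this trace has energy $rn(r)$ in $D_r$. By Lemma 4.2(ii),
$$\mu(D_r)\le rn(r)+Ch^{-1/2}r^2\qquad\text{for almost every small }r.$$
The coarea formula gives $\int_{r_1}^{r_2}n\,dr=\int_{D_{r_2}\setminus D_{r_1}}q\,d\mu$, where
$$q(y)=\frac{\big|\partial_\tau\|y-x\|\big|}{\|\tau\|}\le1 .$$
By strict convexity, $q=1$ only where $\tau$ is radial. Combining these facts,
$$\frac{\mu(D_{r_2})}{r_2}-\frac{\mu(D_{r_1})}{r_1}+Ch^{-1/2}(r_2-r_1)\ge\int_{D_{r_2}\setminus D_{r_1}}\frac{1-q}{\|y-x\|}\,d\mu.\tag{4.4}$$
In particular, $\mu(D_r)/r$ has a limit as $r\to0$.

Blow-ups of $\mathcal E$ at $x$ have locally bounded energy and are almost minimizing with constants tending to zero. The usual cut-and-paste argument (as in [Mag, Theorem 21.14]) gives a subsequence that converges in $L^1_{\rm loc}$, together with its energy measures, to a locally minimizing partition. For the limit, the ratio $\mu(D_r)/r$ is constant and (4.4) holds without the error term. So the limit is a cone. Its energy is locally finite, so it has finitely many rays.

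*Step 3: there are finitely many singular points.* Call $x$ *singular* if every neighborhood of $x$ meets at least three phases in positive measure. Suppose that singular points $x_n\ne x$ converge to $x$. Blow up at $x$ with $r_n=|x_n-x|$, and assume that $(x_n-x)/r_n\to z$.

The limit cone has at most two phases in some disk $B_{2\delta}(z)$. Let $Z$ be the complement of these phases in $\mathcal E$. Then $|Z\cap B_{\delta r_n}(x_n)|=o(r_n^2)$, which contradicts Lemma 4.2(iii). Since $K_k$ is compact, the singular set is finite.

*Step 4: the edges.* Near any other point of $K_k$ only two phases occur, and each is an almost minimizer of the $\phi$-perimeter. In the plane, the boundary of such a set is a $C^1$ curve [DPM]. By (4.3) and (2.1), $\xi$ has a continuous derivative along this curve. So the curve is $C^2$ and satisfies (4.2).

The components of the nonsingular part of $K_k$ thus have finite total length and uniformly bounded curvature. Each is a loop, or an arc that ends at singular points and is $C^2$ up to its ends. Each one either joins two distinct singular points or closes up, and in the second case it turns by at least $\pi$. Their lengths are therefore bounded below, so they are finite in number.

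At least three ends meet at each singular point. Integrating by parts in (4.3) gives the balance of forces.

*Step 5: the angles.* Let two consecutive ends make an angle $\vartheta\ge0$ and enclose phase $j$. Let $i$ and $l$ be the phases on their other sides, possibly with $i=l$. Give to phase $i$ the part of the enclosed sector within distance $r$ of the junction. The energy changes by at most
$$r\big(-c\,(\sigma_{ij}+\sigma_{jl}-\sigma_{il})+C\vartheta\big)+o(r),$$
where $c,C$ depend only on $\sigma$ and $\phi$. The area changed is $O(r^2)$. Lemma 4.2(ii) and the strict triangle inequality give $\vartheta\ge\vartheta_0$. ∎

By (4.2), Lemma 4.2(iv) and Lemma 3.1,
$$\varepsilon(\mathcal E_k,\lambda^k)\le Cv_k,\qquad|\lambda^k|\le C(1+v_k).\tag{4.5}$$
Fix $v_*\in(0,1]$ so small that $v_k\le v_*$ implies $\varepsilon(\mathcal E_k,\lambda^k)\le\varepsilon_0$. Call a step $k\geq1$ *good* if $v_k\le v_*$. For $h_0$ small, a good step has the exact areas. Hence $J_k=P(\mathcal E_k)$, and Theorem 1.2 and Corollary 3.4 apply to it.

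### 4.3. Further estimates

The $L^1$ distance does not control the position of a thin cell. For that we localize the energy inequality. For two phases without constraint, a sharper localized inequality of Brakke type is proved in [DGS].

**Lemma 4.4.** *For $k\ge2$ and every Lipschitz function $f:\mathbb R^2\to[0,1]$,*
$$\int f\,d\mu_k\le\int f\,d\mu_{k-1}+C(1+\operatorname{Lip}f)\,hv_k+Chv_k^2 .$$

*Proof.* Let $S=\mathcal E_k\Delta\mathcal E_{k-1}$. By Lemma 4.2(v) and (4.1), $|S|\le Chv_k\le C\sqrt h$. For $t\in(0,1)$, let $\mathcal E^t$ agree with $\mathcal E_{k-1}$ on $\{f>t\}$ and with $\mathcal E_k$ elsewhere. Then $\mathcal D(\mathcal E^t,\mathcal E_{k-1})\le h^2v_k^2$. For almost every $t$,
$$P(\mathcal E^t)\le\mu_{k-1}(\{f>t\})+\mu_k(\{f\le t\})+Cb(t),\qquad b(t):=\mathcal H^1(S\cap\{f=t\}).$$
By the coarea formula, $\int_0^1b\,dt\le|S|\operatorname{Lip}f$.

Next we restore the areas. Let $X_i$ be the fields of Lemma 3.1 for $\mathcal E_k$, and let $T_a=\mathrm{id}+\sum_ia_iX_i$. The areas of $T_a(\mathcal E^t)$ are quadratic polynomials in $a$ with bounded coefficients. Their linear part has matrix $Q^T+O(|S|)$, and their constant terms are within $|S|$ of the areas of $\mathcal E_k$. For $h_0$ small, there is thus $a$ with $|a|\le C|S|$ such that $T_a(\mathcal E^t)$ has the same areas as $\mathcal E_k$.

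We have $P(T_a\mathcal E^t)\le(1+C|a|)P(\mathcal E^t)$. For $x\in E^t_i$, the difference $c_i(T_ax)-c_i(x)$ is at most $C|a|$. It vanishes if $x\notin S$ and $d(x)>C|a|$. Changing variables and using Lemma 4.2(v),
$$\mathcal D(T_a\mathcal E^t,\mathcal E_{k-1})\le(1+C|a|)\Big(h^2v_k^2+C|a|\big(|S|+|a|\big)\Big)\le Ch^2v_k^2 .$$
Minimality of $\mathcal E_k$ now gives $P(\mathcal E_k)\le(1+Chv_k)P(\mathcal E^t)+Chv_k^2$. Hence
$$\mu_k(\{f>t\})\le\mu_{k-1}(\{f>t\})+Cb(t)+Chv_k+Chv_k^2 .$$
Integrate in $t$. ∎

We also need a barrier for the steps that are not good.

**Lemma 4.5.** *Fix $x\in\mathbb R^2$ and let $r_k=\operatorname{dist}(x,K_k)$. There is $C_1$ such that, if $r_{k-1}\ge2C_1\sqrt h$, then $r_k\ge r_{k-1}-C_1\sqrt h$ and*
$$r_{k-1}-r_k\le Ch\big(r_k^{-1}+1+v_k\big).$$

*Proof.* Let $i$ be the phase of $\mathcal E_{k-1}$ at $x$. By Lemma 4.2(i), the disk of radius $r_{k-1}-C_1\sqrt h$ about $x$ lies in phase $i$ of $\mathcal E_k$. This proves the first claim.

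Suppose that $r_k<r_{k-1}$, and let $y\in K_k$ be a point nearest to $x$. By Lemma 2.2, $y$ is not a junction. Orient the edge through $y$ with phase $i$ on its left, and let $j$ be the phase on its right. The edge touches $B_{r_k}(x)$ from outside, so $\kappa^\phi(y)\le C/r_k$. Moreover, $c_i(y)=0$ and $c_j(y)\ge c\,(r_{k-1}-r_k)$. Conclude by (4.2) and (4.5). ∎

## 5. Long-term Convergence

Let $\rho=\operatorname{dist}(\cdot,\mathcal V)$, and recall that $0\in\mathcal V$. Theorem 1.2 and (4.5) give
$$\rho(J_k)^\alpha\le Cv_k\tag{5.1}$$
at good steps. At the other steps this holds trivially. Since $\mathcal V$ is finite and $\alpha<1$, the function
$$\Psi(J)=\int_0^J\rho(r)^{-\alpha}\,dr$$
is finite and continuous. For $l\le k$, put $\omega(l,k)=\Psi(J_l)-\Psi(J_k)$.

### 5.1. Uniform bounds for the discrete flow

The first lemma is the length estimate of Łojasiewicz and Kurdyka [Kur] in discrete form; compare [AtB]. It holds across all critical levels.

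**Lemma 5.1.** *For $0\le l<k$,*
$$\sum_{n=l+1}^k(hv_n+hv_n^2)+(J_l-J_k)\le C\omega(l,k).$$

*Proof.* It suffices to treat $l=k-1$. Let $\Delta=J_{k-1}-J_k\ge hv_k^2$ and $\omega=\omega(k-1,k)$. We may assume $\Delta>0$. Since $\rho\le M$ on $[0,M]$, we have $\Delta\le C\omega$. It remains to bound $hv_k$.

If $\Delta\le\rho(J_k)$, then $\rho\le2\rho(J_k)$ on $[J_k,J_{k-1}]$. By (5.1),
$$\omega\ge c\,\Delta\,\rho(J_k)^{-\alpha}\ge c\,\Delta/v_k\ge c\,hv_k .$$
If $\Delta>\rho(J_k)$, then $\rho\le2\Delta$ on that interval. Since $\alpha\ge\frac12$ and $h\le1$,
$$\omega\ge c\,\Delta^{1-\alpha}\ge c\,\Delta^{1/2}\ge c\,hv_k .\qquad∎$$

**Proposition 5.2 (Distance comparison).** *There is $\omega_0\in(0,1)$ with the following property. If $1\le l<k$ and $\omega:=\omega(l,k)\le\omega_0$, then*
$$K_k\subset\mathcal N_{C(\sqrt\omega+\sqrt h)}(K_l).$$
*If both steps are good, the Hausdorff distance between $K_l$ and $K_k$ is at most $C\sqrt\omega$.*

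*Proof.* Lemmas 4.4 and 5.1 give, for Lipschitz $f:\mathbb R^2\to[0,1]$,
$$\int f\,d\mu_k-\int f\,d\mu_l\le C(1+\operatorname{Lip}f)\,\omega.\tag{5.2}$$
Suppose first that $k$ is good. Let $x\in K_k\setminus K_l$ and $r=\min\{r_0,\operatorname{dist}(x,K_l)\}$. Take $f(y)=(1-|y-x|/r)_+$. By Corollary 3.4(1), inequality (5.2) gives $cr\le C\omega/r$. For $\omega_0$ small, it follows that $\operatorname{dist}(x,K_l)\le C\sqrt\omega$.

If $l$ is also good, the total masses of $\mu_l$ and $\mu_k$ differ by $J_l-J_k\le C\omega$. Applying (5.2) to $1-f$ then gives the same inequality with $\mu_k$ and $\mu_l$ interchanged. The second assertion follows.

For general $k$, let $j$ be the last good step in $(l,k]$, or let $j=l$ if there is none. Then $K_j\subset\mathcal N_{C\sqrt\omega}(K_l)$. All steps in $(j,k]$ have $v_n>v_*$, so Lemma 5.1 gives
$$\sum_{n=j+1}^kh(1+v_n)\le C\omega .$$
Let $x\in K_k$, $r_n=\operatorname{dist}(x,K_n)$ and $\delta=C_2(\sqrt\omega+\sqrt h)$, with $C_2\ge C_1$. Suppose that $r_j>3\delta$. Let $n>j$ be the first index with $r_n<2\delta$; it exists because $r_k=0$. Lemma 4.5 applies to each step from $j+1$ to $n$, and all the distances involved are at least $\delta$. Summing,
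$$\delta\le r_j-r_n\le C\omega\,(\delta^{-1}+1).$$
This is impossible if $C_2$ is large. Hence $K_k\subset\mathcal N_{3\delta}(K_j)$. ∎

**Proof of Theorems 4.1 and 1.3.** The sequence $\Psi(J_k)$ is nonincreasing and lies in $[0,\Psi(M)]$. We can therefore split the indices $k\ge1$ into at most $1+\Psi(M)/\omega_0$ consecutive blocks, on each of which it varies by at most $\omega_0$.

Use Proposition 5.2 within each block. Use Lemma 4.2(i) for the first step and for the steps between blocks. This gives $K_k\subset\mathcal N_C(K_0)$ for all $k$. By Lemma 4.2(i) again,
$$\mathcal E_k\Delta\mathcal E_0\subset\mathcal N_R(K_0)\qquad\text{for all }k,$$
with $R$ independent of $h$.

Lemma 4.2(v), (4.1) and the Cauchy–Schwarz inequality give
$$|\mathcal E^h(s)\Delta\mathcal E^h(t)|\le C(|t-s|+h)^{1/2}\qquad\text{for }s,t\ge h .$$
The first step changes an area of at most $|\mathcal N_{C\sqrt h}(K_0)|$, which tends to zero because $|K_0|=0$. Compactness in $BV$ and the Arzelà–Ascoli theorem now give a flat flow. The properties in Theorem 4.1 follow from these estimates, (4.1) and lower semicontinuity.

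Finally, Lemmas 4.2(v) and 5.1 give
$$\sum_{n=l+1}^k|\mathcal E_n\Delta\mathcal E_{n-1}|\le C\omega(l,k)\le C\Psi(M)\qquad\text{for }1\le l<k.\tag{5.3}$$
Passing to the limit proves Theorem 1.3. ∎

### 5.2. Proof of Theorem 1.1

Let $h_n\to0$ be the sequence defining the flow. By Helly's theorem, we may assume that $J_{h_n}(\mathcal E^{h_n}(t))$ converges for every $t$ to a nonincreasing function $J(t)$. Let $J_\infty=\lim_{t\to\infty}J(t)$, and note that $P(\mathcal E(t))\le J(t)\le P(\mathcal E_0)$. In this proof, $C$ may depend on the flow.

*Step 1: decay of the energy.* By (4.1), (5.1) and dominated convergence,
$$J(s)-J(t)\ge c\int_s^t\rho(J(r))^{2\alpha}\,dr\qquad\text{for }s<t.$$
Hence $J_\infty\in\mathcal V$. For large $t$ we have $\rho(J(t))=y(t):=J(t)-J_\infty$, and so $t\,y(2t)^{2\alpha}\le Cy(t)$. Iterating along dyadic times gives $y(t)\le Ct^{-1/(2\alpha-1)}$. Therefore, for $t\ge1$,
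$$\Omega(t):=\Psi(J(t))-\Psi(J_\infty)\le Ct^{-2\beta},\qquad\beta:=\frac{1-\alpha}{2(2\alpha-1)} .$$
By (5.3), $|\mathcal E(t)\Delta\mathcal E(t')|\le C\Omega(t)$ for $t'>t\geq1$. Thus $\mathcal E(t)$ converges in $L^1$ to a cluster $\mathcal E_\infty$ with areas $m_i$, and
$$|\mathcal E(t)\Delta\mathcal E_\infty|\le C\Omega(t).$$

*Step 2: convergence of the interfaces.* Let $T$ be an integer. By (4.1), the $n$-th discrete flow has a step $k_n(T)$, with $\lfloor T/h_n\rfloor<k_n(T)\le\lfloor(T+1)/h_n\rfloor$, such that
$$\limsup_{n\to\infty}v_{k_n(T)}^2\le y(T).$$
Choose $T_1$ such that $y(T_1)<v_*^2$ and $\Omega(T_1)<\omega_0$. For each $T\ge T_1$, the step $k_n(T)$ is then good for large $n$.

Along a diagonal subsequence, $K_{k_n(T)}$ converges in Hausdorff distance to a compact set $K^T$, for every $T\ge T_1$. By Proposition 5.2, the distance between $K^T$ and $K^{T'}$ is at most $C\sqrt{\Omega(T)}$ for $T'>T$. So $K^T$ converges to a compact set $K^\infty$, with the same bound.

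Fix $t'>t\ge T+1$. By Proposition 5.2, all interfaces of the $n$-th discrete flow from step $k_n(T)$ up to time $t'$ lie within $C\sqrt{\Omega(T)}+o(1)$ of $K^\infty$. By Lemma 4.2(i), no point at a greater distance changes phase during these steps, after enlarging the $o(1)$ term. Letting $n\to\infty$ and then $t'\to\infty$, we obtain
$$\mathcal E(t)\Delta\mathcal E_\infty\subset\mathcal N_{C\sqrt{\Omega(T)}}(K^\infty).$$
Take $T=\lfloor t\rfloor-1$. For the bounded range of times not covered, use Theorem 1.3. This proves (1.2) with $K^\infty$ in place of $\Gamma_\infty$.

*Step 3: the limit is stationary.* For each $T\geq T_1$, choose $n=n(T)$ large, and let $\mathcal G^T$ be step $k_n(T)$ of the $n$-th discrete flow. These are regular clusters with areas $m_i$ and uniformly bounded chambers. By (4.5), (5.3) and the preceding steps, we can arrange that, as $T\to\infty$,
$$\mathcal G^T\to\mathcal E_\infty,\qquad K(\mathcal G^T)\to K^\infty,\qquad P(\mathcal G^T)\to J_\infty,$$
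and that their defects $\varepsilon$ tend to zero. Corollary 3.4(2) gives a stationary network $\Gamma_\infty$ that bounds $\mathcal E_\infty$. Its image is $K^\infty$ and its energy is $J_\infty$.

Finally, by lower semicontinuity,
$$P(\mathcal E_\infty)\le\liminf_{t\to\infty}P(\mathcal E(t))\le\limsup_{t\to\infty}P(\mathcal E(t))\le J_\infty=P(\Gamma_\infty).\tag{5.4}$$
If the arcs do not overlap, the two ends of this chain agree. ∎

**Proof of Corollary 1.4.** Take $M=P_{\min}+1$. Choose $\delta_0\le1$ such that $\mathcal V$ does not meet $(P_{\min},P_{\min}+\delta_0]$. Since $J_\infty\in\mathcal V$ and
$$P_{\min}\le P(\mathcal E_\infty)\le J_\infty\le P_{\min}+\delta_0,$$
we have $J_\infty=P_{\min}$. Now use (5.4). ∎

## Appendix A. Flat Flow Standard Estimates

The strict triangle inequality enters through the following comparison, a form of Leonardi's elimination argument [Leo].

**Lemma A.1.** *Let $I$ be a set of one or two phases, and let $Z$ be the complement of $\bigcup_{i\in I}E_i$. Fix $x$ and put $A(r)=|Z\cap B_r(x)|$. For almost every $r$, there is a partition $\mathcal E'$ that uses only the phases in $I$ inside $B_r(x)$, such that $\mathcal E'\Delta\mathcal E=Z\cap B_r(x)$ and*
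$$P(\mathcal E')\le P(\mathcal E)-c\sqrt{A(r)}+CA'(r).$$

*Proof.* Write $B=B_r(x)$. We first construct $\mathcal E'$ with
$$\mu_{\mathcal E'}(B)\le\mu_{\mathcal E}(B)-c\operatorname{Per}(Z;B).\tag{A.1}$$
If $I$ is a single phase, fill $B$ with it.

If $I=\{i,j\}$, put $f_k=\frac12(\sigma_{ik}-\sigma_{jk}+\sigma_{ij})$. Then $f_i=0$, $f_j=\sigma_{ij}$, and all $f_k$ lie in $[0,\sigma_{ij}]$. The strict triangle inequality gives $|f_k-f_l|\le\sigma_{kl}-c$ whenever $k\ne l$ and $\{k,l\}\ne I$. So the function $f=\sum_kf_k1_{E_k}$ satisfies
$$\int_B\phi(Df)\le\mu_{\mathcal E}(B)-c\operatorname{Per}(Z;B).$$
By the coarea formula, there is $t\in(0,\sigma_{ij})$ such that $\sigma_{ij}$ times the $\phi$-perimeter of $\{f>t\}$ in $B$ is at most $\int_B\phi(Df)$. Inside $B$, give $\{f>t\}$ to phase $j$ and the rest to phase $i$. This proves (A.1).

For almost every $r$, the new interface on $\partial B$ costs at most $C\mathcal H^1(Z\cap\partial B)=CA'(r)$. The isoperimetric inequality gives $\operatorname{Per}(Z;B)+A'(r)\ge c\sqrt{A(r)}$, and the lemma follows. ∎

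**Proof of Lemma 4.2.**

(i) Suppose that $\mathcal E_k\Delta\mathcal E_{k-1}$ has positive measure in every disk about $x$, and that $d_0=d(x)>0$. The disk $B_{d_0}(x)$ lies in one phase $l$ of $\mathcal E_{k-1}$. Apply Lemma A.1 to $\mathcal E_k$ with $I=\{l\}$. For almost every $r<d_0/2$, minimality gives
$$c\sqrt A+\frac{c\,d_0}hA\le CA'+\frac C{\sqrt h}A .$$
If $d_0/\sqrt h$ is large, the last term is absorbed. Then $c\sqrt A\le CA'$, so $A(r)\ge cr^2$. Since $A'\le2\pi r$, we also get $d_0r^2/h\le Cr$. Letting $r\to d_0/2$ gives $d_0^2\le Ch$.

(ii) If $d\le C\sqrt h$ at the center of the disk, then every $c_i$ is at most $C\sqrt h$ on it, and the claim follows from minimality. Otherwise, by (i), the cluster $\mathcal E_k$ has no interface near the disk, and the claim is trivial.

(iii) By (ii) and Lemma A.1, $c\sqrt A\le CA'+Ch^{-1/2}A$. Since $A\le\pi r^2$, the last term is absorbed for $r\le c\sqrt h$. Integration gives $A(r)\ge cr^2$.

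For $x\in K_k$, this shows that no phase fills more than a fraction $1-c$ of $B_r(x)$. Some phase fills at least a fraction $1/(N+1)$. The relative isoperimetric inequality then gives the lower energy bound. The upper bound follows from (ii), by filling the disk with one phase.

(iv) Let $x\in K_k$ with $d(x)>0$, and let $B=B_r(x)$ with $r=c\,d(x)$ and $c$ small. By (i), the estimates in (iii) apply to $B$. This disk lies in a single phase of $\mathcal E_{k-1}$, so
$$\int_{B\cap(\mathcal E_k\Delta\mathcal E_{k-1})}d\;dy\ge c\,d(x)^3\ge c\int_Bd^2\,d\mu_k .$$
Sum over a Besicovitch cover of $K_k\cap\{d>0\}$.

(v) By (iii) for $\mathcal E_{k-1}$, a maximal $\ell$-separated subset of $K_{k-1}$ has at most $C/\ell$ points. Hence $|\{d\le\ell\}|\le C\ell$. By Chebyshev's inequality,
$$|\mathcal E_k\Delta\mathcal E_{k-1}|\le C\ell+Ch^2v_k^2/\ell .$$
Take $\ell=hv_k$, which is at most $\sqrt{Mh}$ by (4.1). If $v_k=0$, let $\ell\to0$ instead. ∎
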